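# Torsion and negative curvature in groups with context-free co-word problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finitely generated torsion group with context-free co-word problem is finite. We also prove that an acylindrically hyperbolic group with context-free co-word problem has no one-ended finitely generated subgroup. Hence neither the Grigorchuk group nor $\mathbb Z^2*\mathbb Z$ is co-context-free, a hyperbolic group is co-context-free only if it is virtually free, and Thompson's group $V$ contains no closed hyperbolic surface group.

## 1. Introduction

Elder, Kambites and Ostheimer [EKO] asked how far nondeterminism enlarges the class of groups whose word problem can be solved with a given kind of memory. They showed that for blind counters it adds nothing. For a stack, the Muller–Schupp theorem [MS, Du] gives the same answer.

A nondeterministic machine can also be asked to certify that a word is *not* trivial. A finitely generated group is *co-context-free* (coCF) if the words representing nontrivial elements form a context-free language. Holt, Rees, Röver and Thomas [HRRT] introduced this class. They showed that the property is independent of the generating set and passes to finitely generated subgroups. Thompson's group $V$ is coCF [LS]. Lehnert's conjecture, in the form given in [BMN], says that every coCF group embeds in $V$.

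**Previous results.** Several obstructions to embedding in $V$ are known. Finitely generated torsion subgroups of $V$ are finite [R], and $V$ contains neither $\mathbb Z^2*\mathbb Z$ [BS] nor a group of intermediate growth [BDPR]. Its finitely generated subgroups are exactly the groups with a faithful context-free action [BDPR, J].

An arbitrary grammar comes with no such action, and much less was known about coCF groups in general. Polycyclic and Baumslag–Solitar coCF groups are virtually abelian [HRRT]. A torsion element of length $n$ has order at most $\exp(O(n^4))$ [BBIP]. To my knowledge, the following problems were open:

- the conjecture of [HRRT] that $\mathbb Z^2*\mathbb Z$ is not coCF;
- whether the Grigorchuk group, or any infinite torsion group, is coCF (see [BMN, CEF]);
- whether closed hyperbolic surface groups are coCF, or even embed in $V$ [BMN, Question 7 of the arXiv version].

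**New results.** We settle all three.

**Theorem A.** *Every coCF torsion group is finite.*

**Theorem B.** *An acylindrically hyperbolic coCF group has no one-ended finitely generated subgroup.*

**Corollary C.**

1. *If $A$ has a one-ended finitely generated subgroup and $B\neq1$, then $A*B$ is not coCF. In particular $\mathbb Z^2*\mathbb Z$ is not coCF, so the class is not closed under free products.*
2. *Let $G$ be finitely generated and acylindrically hyperbolic. Suppose that it is finitely presented, or that its finite subgroups have bounded order. Then $G$ is coCF if and only if it is virtually free.*
3. *Every hyperbolic subgroup of $V$ is virtually free.*

*Proof.* For (1), use the action on the Bass–Serre tree. The groups in (2) are accessible [Du, Li], so each is virtually free or has a one-ended finitely generated subgroup. Virtually free groups are coCF [HRRT]. Part (3) follows from (2) and [LS]. ∎

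Lehnert's conjecture itself is not proved here.

**Method.** We attach a subgroup to each piece of a derivation tree. It records how the value of the word can change when that piece is replaced. This develops the interchange argument of Mitrana and Stiebe used in [EKO], and the triangulations of [MS]. These subgroups then play the role that point stabilisers play in $V$. The final commutator is inspired by [BS], and the use of the space of subgroups by [LM].

## 2. Pieces of derivation trees

Let $G$ be an infinite coCF group with a finite symmetric generating set $X$. In group formulas, a word stands for its value. A word is *trivial* if its value is $1$.

Fix a grammar in Chomsky normal form for the nontrivial words, in which every nonterminal derives some word. Let $\nu$ be the number of nonterminals and put $\lambda=2^\nu$.

A *closed piece* is a derivation tree for $A\Rightarrow^*x$, with $x\in X^*$. Its *type* is $A$ and its *value* is $(x,1)\in G\times G$.

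An *open piece* is a derivation tree for $A\Rightarrow^*xBy$, possibly with no steps. Its type is $(A,B)$ and its value is $(x,y^{-1})$. The leaf $B$ is its *hole*, and the path from the root to the hole is its *spine*. Stacking open pieces multiplies their values.

The words $x,y$ are *sides* 1 and 2, and their total length is the *length* of the piece. *Nodes* are the vertices labelled by nonterminals. A *point* is a gap between letters or an extremity of a side. Every node spans an interval whose two *ends* are points.

A piece is *placed* if each side is drawn as a path in the Cayley graph. Each point then has a *position* in $G$, and subpieces inherit placements.

If a path starts at $p$ and its label $u$ is replaced by $u'$, its endpoint is multiplied on the left by the *discrepancy* $pu'u^{-1}p^{-1}$. If several disjoint subpaths are relabelled, their discrepancies multiply from left to right.

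Let $U_\theta\subseteq G\times G$ be the set of values of pieces of type $\theta$. Let $\mathfrak p$ be a placed piece of type $\theta$ and value $\mathbf v$. Let $\mathbf p\in G\times G$ record the positions of the start of $x$ and the end of $y$, with second coordinate $1$ if $\mathfrak p$ is closed. Put
$$\Delta(\mathfrak p)=\mathbf p\,U_\theta\mathbf v^{-1}\mathbf p^{-1}.$$
This is the set of pairs $(\delta_1,\delta_2^{-1})$, where $\delta_1,\delta_2$ are the discrepancies on the two sides when $\mathfrak p$ is replaced by a piece of the same type.

For a submonoid $M\subseteq G\times G$, define the subgroup
$$K_1(M)=\{k\in G:(k,1)\text{ is a unit of }M\},$$
and define $K_2(M)$ similarly. Let $M(\mathfrak p)$ be the monoid generated by $\Delta(\mathfrak p)$, and put $K_j(\mathfrak p)=K_j(M(\mathfrak p))$. This group does not depend on the placement of the other side. For closed pieces we identify $G\times1$ with $G$ and write $K(\mathfrak p)$.

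A *pump* is the part of a tree between two distinct nested nodes with the same label. It can be deleted or doubled. We use four elementary facts.

**(P1)** If $\mathfrak q$ is a closed subpiece in side $j$ of $\mathfrak p$, then $K(\mathfrak q)\le K_j(\mathfrak p)$. If $\mathfrak q$ is the subpiece between two spine nodes, then $\Delta(\mathfrak q)\subseteq\Delta(\mathfrak p)$. Both follow by replacing $\mathfrak q$ inside $\mathfrak p$.

**(P2)** Deleting and doubling a pump of $\mathfrak p$ gives the following.

- If one side of the pump is trivial and the other runs from $p$ to $p'$ in side $j$, then $p'p^{-1}\in K_j(\mathfrak p)$.
- Suppose that its sides are powers $a^d,a^e$ of a letter $a$, placed in $\langle a\rangle$. If both lie in side $j$, then $a^{d+e}\in K_j(\mathfrak p)$. If they lie in different sides, the value of the pump is a unit of $M(\mathfrak p)$.

**(P3)** A closed piece longer than $\ell\ge1$ has a closed subpiece with length in $(\ell,2\ell]$: keep passing to the longer child. A closed piece longer than $\lambda$ has a pump of length between $1$ and $\lambda$, as in the usual pumping lemma.

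**(P4)** Let $I$ be a proper subinterval of a side, in which all closed subpieces have length at most $\lambda$. Then there is a chain of at least $|I|/(2\lambda)$ nested nodes, each with one end in $I$ and the other beyond $I$, always in the same direction. Successive ends in $I$ are between $1$ and $\lambda$ letters apart.

To prove (P4), note that the maximal nodes inside $I$ tile it. If a tile is a left child, its parent extends to the right of $I$, and all later tiles are also left children. The symmetric statement holds for right children. Take the parents of the more numerous kind.

## 3. Periodic words

Let $z$ be a nonempty trivial word, and consider the periodic path $\cdots zzz\cdots$ in which every copy of $z$ starts at $1$. A *$(z,\kappa)$-piece* is a piece of length at most $\kappa|z|$ whose sides are placed along this path, with a distinguished *main side* containing two consecutive copies of $z$. Write $K(\mathfrak p)$ for the group of the main side. For given $z$ and $\kappa$ there are only finitely many such placed pieces.

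**Lemma 1 (localisation).** *For every $\beta$ there is $\kappa=\kappa(\beta)$ such that, for all $z$, $\ell_0$ and $g\in G$, the following holds for large $R$.*

*Let the sides of a placed piece $\mathfrak p$ be divided into at most $\beta$ segments. Each segment is a factor of $z^R$, a short word (of length at most $\ell_0$, possibly empty), or a run (a power of a letter). Suppose that one segment in side $j$ is the whole of $z^R$ and starts at $1$. Then one of the following holds.*

1. *Some pump of $\mathfrak p$ has one side trivial and the other a nonempty part of a run.*
2. *There is a $(z,\kappa)$-piece $\mathfrak q$ with $K(\mathfrak q)\le K_j(\mathfrak p)$. Moreover, if $\mathfrak p$ is closed and $g\in K(\mathfrak q)$, then $g\in\Delta(\mathfrak p)$.*

*Proof.* Put $\kappa=160\beta$ and $\ell=\kappa|z|/2$. Give weight $1$ to the letters in segments of the first kind. Give weight $0$ to all other letters and to the hole. The total weight is $n\le\beta R|z|$.

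Call a node *big* if it spans weight greater than $\ell$. At most $n/\ell$ big nodes have no big child, and at most $n/\ell$ have two. The remaining big nodes form at most $2n/\ell$ paths. Cut each path greedily into open pieces of weight at most $2\ell$, all but the last having weight greater than $\ell$. Add the closed pieces rooted at the children of minimal big nodes.

This gives at most $5n/\ell$ pieces of weight at most $\kappa|z|$. Their sides, at most $R/8$ in number, partition the word.

Below, "many" means a number tending to infinity with $R$, uniformly in $\mathfrak p$. At least $R/4$ disjoint copies of $z^2$ in the given segment are uncut, and each piece contains at most $\kappa$ of them. So many pieces have a side containing such a copy. Call that side their main side.

Discard the boundedly many pieces with a side that contains the hole of $\mathfrak p$, contains a letter of a short segment, or crosses a boundary between segments. Among the roots of the remaining pieces, either many are pairwise disjoint or many are pairwise nested.

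*Disjoint roots.* All but two of them span intervals inside the given segment. By (P3), each such interval contains a closed $(z,\kappa)$-piece. Many of these are copies of a single placed piece $\mathfrak q$, and (P1) gives $K(\mathfrak q)\le K_j(\mathfrak p)$.

If $g\in K(\mathfrak q)$, then $g$ is a product of elements of $\Delta(\mathfrak q)$. The number of factors can be bounded independently of $R$, since there are finitely many possible $\mathfrak q$. Realise these factors in successive copies of $\mathfrak q$. This proves (2).

*Nested roots.* All but the innermost piece are open. Pass to many pieces that agree in:

- whether the main side is the left or the right side;
- the label of the root;
- the position of the root's end in the main side;
- the segment containing the root's other end.

If this last segment is a run and two of the other ends are distinct points, then (1) holds. Otherwise the other ends take boundedly many positions, so two have the same position. The two roots then bound a pump with both sides trivial.

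The outer of the two pieces, $\mathfrak q$, is the top part of this pump. Its other side is empty or a factor of $z^R$. After translating that side, $\mathfrak q$ is a $(z,\kappa)$-piece.

Let $\mathfrak q$ have type $\theta$ and value $\mathbf v$. Replacing it inside the pump gives pumps of every value in $U_\theta\mathbf v^{-1}$. Stacking gives pumps of every value in the monoid generated by this set. So for each $k\in K(\mathfrak q)$ we can insert, at the root of $\mathfrak q$, a pump that has discrepancy $k$ on the main side and adds a trivial word on the other. This proves (2). ∎

Put $\kappa_0=\kappa(2)$.

**Corollary 2.** *For every nonempty trivial word $z$ and every $g\ne1$, some $(z,\kappa_0)$-piece $\mathfrak q$ has $g\notin K(\mathfrak q)$.*

*Proof.* Apply Lemma 1 to a derivation tree $\mathfrak p$ of $z^Rw$ from the start symbol, where $w$ represents $g^{-1}$. If $g\in\Delta(\mathfrak p)$, the grammar would generate a trivial word. ∎

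Let $Y$ be a finite set of nonempty words whose values generate, as a monoid, a group $G_Y$. A *$\mu$-tour* is a nonempty trivial word in $Y^*$ whose path visits every product of at most $\mu$ elements of $Y$.

If $H\le G$ and $[G_Y:H\cap G_Y]>\mu$, then a $\mu$-tour started anywhere in $G_Y$ meets more than $\mu$ right cosets of $H$. Indeed, the set of cosets reachable in at most $i$ steps grows strictly with $i$ until it is the whole orbit.

The next lemma uses the fact that a derivation tree pairs its two sides in opposite orders.

**Lemma 3.** *Given $Y,\ell,\kappa$, there is a nonempty trivial word $z\in Y^*$ such that every $(z,\kappa)$-piece $\mathfrak p$ either has a closed subpiece longer than $\ell$ in its main side, or satisfies $[G_Y:K(\mathfrak p)\cap G_Y]<\infty$.*

*Proof.* Let $\rho$ be the size of the ball of radius $\ell$ in $G$. Put $J=\kappa+2$ and $B_0=\{1\}$. For $j=1,\dots,J$, choose a $\nu\rho|B_{j-1}|$-tour $f_j$ longer than $2\ell$, and let $B_j$ be the set of positions visited by $f_1,\dots,f_j$. Then choose $n_J,\dots,n_1$ with
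$$n_j>(\kappa+1)\sum_{i>j}n_i|f_i|.$$
Put $z=f_1^{n_1}\cdots f_J^{n_J}$. The letters of $f_j^{n_j}$ have *level* $j$.

Suppose that $\mathfrak p$ satisfies neither alternative. Then it is open, and successive ends of spine nodes in its main side are at most $\ell$ apart. Fix a copy of $z$ in the main side.

For each copy of $f_j$ in it, consider the spine nodes with an end in the interior of that copy. Their other ends span an interval in the other side, which we say the copy *faces*. Different copies face intervals with no common letter, in the reverse order.

Each copy of $f_j$ faces a letter of level at least $j$. Otherwise the other ends would take at most $|B_{j-1}|$ positions. By (P2), two spine nodes with the same label, whose other ends have the same position, have their main ends in the same right coset of $K(\mathfrak p)$. So $f_j$ would meet at most $\nu\rho|B_{j-1}|$ cosets, contrary to its choice.

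The other side has letters in at most $\kappa+1$ copies of $z$, so it has fewer than $n_j$ letters of level greater than $j$. Hence some copy of $f_j$ faces a letter of level exactly $j$. These letters occur in the order $J,J-1,\dots,1$. They therefore lie in $J>\kappa+1$ different copies of $z$, a contradiction. ∎

## 4. Proof of Theorem A

Suppose that $G$ is an infinite torsion group. Then every submonoid of $G$ is a subgroup.

For each nonterminal $A$, put $H_A=\langle U_AU_A^{-1}\rangle$ and fix $u_A\in U_A$. A closed piece of type $A$ running from $p$ to $q$ has group $K$ satisfying
$$K=pH_Ap^{-1},\qquad Kq=Kpu_A.\tag{1}$$

Call two nonterminals *equivalent* if each occurs in a derivation from the other. If $A\Rightarrow^*xBy$, then $xH_Bx^{-1}\le H_A$. If also $B\Rightarrow^*x'Ay'$, then equality holds, because $xx'$ has finite order. So a closed piece and a closed subpiece of equivalent type have the same group.

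Call $Y$ a *track* if $G_Y$ is infinite. A *refinement* of $Y$ is a track contained in $Y^*$. A *thin piece* of $Y$ is a closed piece $\mathfrak p$, placed along a path from $1$ labelled in $Y^*$, with $[G_Y:K(\mathfrak p)\cap G_Y]=\infty$. Closed subpieces of thin pieces are thin. Thin pieces of a refinement are thin pieces of $Y$.

**Lemma 4.** *For some track, the thin pieces have bounded length.*

*Proof.* Start with $Y=X$ and treat the equivalence classes in turn, each after all other classes reachable from it. Let $\mathcal S$ be the current class. Suppose that thin pieces with types in earlier classes have length at most $\ell\ge1$. We refine $Y$ so as to bound those with type in $\mathcal S$.

*Step 1: reduction to finitely many groups.* Let $\mathfrak p$ be thin, with type in $\mathcal S$ and group $K$. Every point of $\mathfrak p$ is within $\ell$ letters of an end of a node labelled in $\mathcal S$, as one sees from the lowest such node above an adjacent letter. All these nodes have group $K$.

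By (1), for each label their left ends lie in one right coset of the normaliser $N_G(K)$, and so do their right ends. Thus $\mathfrak p$ meets at most $\mu$ right cosets of $N_G(K)$, where $\mu$ is independent of $\mathfrak p$.

Replace $Y$ by $\{yf:y\in Y\}$, where $f$ is a $\mu$-tour. Every sufficiently long piece now contains $f$. If it is thin with type in $\mathcal S$, its group therefore has at most $\mu$ conjugates under $G_Y$. By (1), the groups of pieces fall into finitely many $G_Y$-conjugacy classes.

So the sufficiently long thin pieces with type in $\mathcal S$ have only finitely many groups. Refine $Y$ to generate a finite index subgroup of $G_Y$ that normalises all of them.

*Step 2: eliminating one of these groups $K$.* We may assume that $G_Y/(K\cap G_Y)$ is infinite, since otherwise no piece with group $K$ is thin.

Consider a closed piece of type $A$ and group $K$ along $y_1\cdots y_n$, with first letter in $y_i$ and last letter in $y_j$. Since $G_Y$ normalises $K$, equation (1) gives
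$$Ky_i\cdots y_{j-1}=K\alpha u_A\beta^{-1},$$
where $\alpha,\beta$ are prefixes of words in $Y$. There are finitely many such cosets. So if $y_1\cdots y_n$ is a shortest $Y$-word for its image in $G_Y/(K\cap G_Y)$, these pieces have length at most a constant $\ell'\ge\ell$.

Let $\mathcal R$ be the set of words over the alphabet $Y$ along which there is no closed piece with group $K$ and length in $(\ell',2\ell']$. As $G_Y$ normalises $K$, this set is defined by finitely many forbidden factors, so it is regular. It contains all the shortest words above, so it has infinitely many values.

Take a finite automaton for $\mathcal R$ in which every state lies on an accepting path. Every path is a product of boundedly many loops and single edges. Hence the loops at some state have infinitely many values, and these values form a group.

This group is finitely generated. Indeed, choose paths $\alpha_r$ to, and $\beta_r$ back from, each state $r$ in the same strongly connected component. The loops $\alpha_r\beta_r$ and $\alpha_ry\beta_{r'}$, for edges $r\xrightarrow{y}r'$, generate it.

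Finitely many loops therefore form a refinement $Y'$ with $Y'^*\subseteq\mathcal R$. Suppose that a thin piece of $Y'$ has type in $\mathcal S$, group $K$ and length greater than $\ell'$. By (P3) it has a closed subpiece with length in $(\ell',2\ell']$. That subpiece is thin and longer than $\ell$, so its type is in $\mathcal S$ and its group is $K$. This contradicts the definition of $\mathcal R$.

Applying Step 2 to each group from Step 1 finishes the class $\mathcal S$. ∎

Take such a track $Y$, with bound $\ell$, and take $z$ from Lemma 3 with $\kappa=\kappa_0$. By that lemma and (P1), the group of every $(z,\kappa_0)$-piece contains a finite index subgroup of $G_Y$. There are finitely many such pieces and $G_Y$ is infinite, so some $g\neq1$ lies in all their groups. This contradicts Corollary 2 and proves Theorem A. ∎

## 5. Groups with a one-ended subgroup

Now let $G$ be any coCF group with a one-ended finitely generated subgroup $G_1$. By Theorem A, $G_1$ contains an element $s$ of infinite order. Fix also an arbitrary element $a\in G$ of infinite order. Choose $X$ to contain $a$, $s$ and generators of $G_1$.

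### 5.1 Large groups can be forced

**Lemma 5.** *For all $c$ and $\kappa$ there is $z$ such that $|K(\mathfrak p)|>c$ for every $(z,\kappa)$-piece $\mathfrak p$.*

*Proof.* Put $e=30\nu\lambda$, and let $m$ be large in terms of $\nu$ and $c$. Since $G_1$ is one-ended, we can successively choose integers $e<N_1<\dots<N_m$ and pairwise disjoint simple paths $r_i$ from $s^{N_i}$ to $s^{-N_i}$. The words
$$y_\pm=s^{N_1}r_1s^{N_1+N_2}r_2\cdots s^{N_{m-1}+N_m}r_ms^{N_m\pm1}$$
have values $s^{\pm1}$. Put $Y=\{y_+,y_-\}$ and $\ell=2|y_+|$. By Lemma 3, (P1) and (P3), it suffices to show that a closed piece along a word of $Y^*$, with length in $(\ell,2\ell]$, has group $K$ of order greater than $c$.

Suppose that $|K|\le c$. The piece meets at most six factors $y_\pm$ and contains one entirely. We may assume that this one starts at $1$.

Call the displayed positive powers of $s$ *rails*, merging adjacent ones. Since $K\cap\langle s\rangle=1$, (P2) shows that no pump has each side either empty or within a rail. In particular, closed subpieces within a rail have length at most $\lambda$.

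If two nodes have the same label, left ends at the same position, and right ends at $q,q'$, then replacing either by the other shows that $q'q^{-1}\in K$. The same holds with left and right exchanged. Let $Q$ be the set of positions of ends of nodes whose other end is at some $s^i$ with $|i|\le e$. Then $|Q|\le2\nu c(2e+1)$.

Form a graph whose vertices are the rails and the points off the rails with position in $Q$. Since the $r_i$ are simple and disjoint, there are at most $6(m+1+|Q|)$ vertices. Join two distinct vertices if some node has an end in each. Spans of nodes do not cross, so the graph is outerplanar. Its degree sum is therefore at most $24(m+1+|Q|)$.

At least $m-1$ rails contain the path from $s^{-e}$ to $s^e$. Applied to such a path, (P4) gives $30\nu$ nested nodes, whose other ends lie in vertices of the graph. No vertex receives more than $\nu$ of these ends, since a repeated label would give a forbidden pump. So each of these rails has at least $29$ neighbours. Thus
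$$29(m-1)\le24(m+1+|Q|),$$
which is false for large $m$. ∎

### 5.2 A finite list of subgroups

Put $\Lambda=\langle a\rangle\times\langle a\rangle$ and $C=\nu\lambda(\nu\lambda+1)$. Consider triples $(\theta,\mathbf v,\pi)$ in which $\theta$ is a type, $\mathbf v\in U_\theta\cap\Lambda$, and

- $\pi=1$ if $\theta$ is closed;
- $\pi=(a^d,a^e)$ with $1\le|d|,|e|\le C$ if $\theta$ is open.

Let $M(\theta,\mathbf v,\pi)$ be the monoid generated by $U_\theta\mathbf v^{-1}$ and $\pi^{\pm1}$. Call its group $K_1$ *basic*, and also its group $K_2$ if $\theta$ is open.

**Lemma 6.** *There is a positive multiple $D$ of $(2C)!$ such that only finitely many basic groups omit $a^D$, and each of those meets $\langle a\rangle$ trivially.*

*Proof.* Fix one of the finitely many pairs $(\theta,\pi)$. Let $\Lambda'$ be $\langle a\rangle\times1$ in the closed case and $\Lambda/\langle\pi\rangle$ in the open case. It is the product of $\mathbb Z$ and a finite group. Call the $\mathbb Z$-coordinate the height.

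The monoid depends only on the image of $\mathbf v$ in $\Lambda'$. So the elements $\mathbf v$ of greatest or least height in $U_\theta\cap\Lambda$ give finitely many monoids.

For every other $\mathbf v$, the image of $(U_\theta\cap\Lambda)\mathbf v^{-1}$ has elements of both positive and negative height. The monoid it generates is then a finite index subgroup of $\Lambda'$. This subgroup is generated by the differences of elements of $U_\theta\cap\Lambda$, so it is independent of $\mathbf v$. Any sufficiently divisible $D$ now works. ∎

Put $b=a^D$. Let $\mathcal L$ be the finite set of groups $a^rKa^{-r}$, where $0\le r<D$ and $K$ is a basic group satisfying
$$b\notin K,\qquad b^\varepsilon Kb^{-\varepsilon}\le K\ \text{ for some }\varepsilon=\pm1.$$
For $L\in\mathcal L$ write
$$L[e]=b^eLb^{-e},\qquad \widehat L=\bigcup_{e\in\mathbb Z}L[e].$$
The sequence $L[e]$ is monotone, so $\widehat L$ is a subgroup normalised by $b$.

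We use words $z=a^NTa^{-2N}Ta^N$, with $T$ trivial. Their periodic paths alternate between copies of $T$ and factors $a^{\pm2N}$, which we call *passes*.

**Lemma 7.** *For every nonempty trivial word $T$ and every $\kappa$, there is a multiple $N$ of $D$ such that every $(z,\kappa)$-piece $\mathfrak p$ with $b\notin K(\mathfrak p)$ has a subpiece $\mathfrak q$ with these properties.*

1. *The sides of $\mathfrak q$ begin and end inside passes, and some side $j$ contains a copy of $T$.*
2. *$K_j(\mathfrak q)\le L[e]\le K(\mathfrak p)$ for some $L\in\mathcal L$ and $e\in\mathbb Z$.*
3. *No pump of $\mathfrak q$ has one side trivial and the other a nonempty part of a pass.*

*Proof.* Since $b\notin K(\mathfrak p)$,
$$a^d\notin K(\mathfrak p)\qquad\text{for }1\le|d|\le2C.\tag{2}$$
By (P2) and (P3), closed subpieces within a pass of the main side have length at most $\lambda$.

Call a pump *short* if each side has length between $1$ and $C$ and lies in the interior of a pass. We claim that every complete pass of the main side contains a side of a short pump.

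Divide the points of each side into *zones*. The interior of a pass is one zone, and every other point is a zone by itself. The number of zones is bounded in terms of $\kappa$ and $|T|$.

Apply (P4) to the given pass with its first and last letters removed. For large $N$, some $\nu+1$ consecutive nodes of the chain have their other ends in one zone. Two of them bound a pump. One side $u$ of this pump lies in the given pass, with $1\le|u|\le\nu\lambda$. The other side $w$ is nonempty by (P2) and (2), so it lies in the interior of a pass.

Suppose that $|w|>C$. At most $\nu\lambda$ steps along the pump's spine contribute to $u$. So either one step contributes more than $\lambda$ letters to $w$, or $\nu$ consecutive steps contribute only to $w$. In both cases there is a pump of length $d\in[1,\nu\lambda]$ all of whose letters lie in $w$.

By (P2), $a^d$ lies in the group of the side of $\mathfrak p$ containing $w$. If that is the main side, this contradicts (2). Otherwise the value of the first pump is a unit of $M(\mathfrak p)$. Combining the two units gives $a^{d|u|}\in K(\mathfrak p)$, again contradicting (2). The claim follows.

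Choose short pumps for two consecutive complete passes of the main side.

*Case 1: one of them has both sides in the main side.* By (P2) and (2), its sides are $a^d$ and $a^{-d}$. They lie in different passes. Let $\mathfrak q$ be the closed piece at its lower node, of type $A$. Then $\mathfrak q$ contains $T$, and $K(\mathfrak q)=a^iKa^{-i}$ for a basic group $K$ omitting $b$.

The pump gives $a^dU_Aa^{-d}\subseteq U_A$. Since the value of $\mathfrak q$ lies in $\langle a\rangle$, it follows that $a^dKa^{-d}\le K$. This gives property 2. Property 3 follows from (P2), as $K\cap\langle a\rangle=1$.

*Case 2: both lie on the spine of $\mathfrak p$.* Let $\mathfrak q$ be the piece between a node of one and a node of the other. Let it have type $\theta$, value $\mathbf v\in\Lambda$ and placement $\mathbf p\in\Lambda$. Let $\pi$ be the value of either pump. By (P1) and (P2),
$$M(\mathfrak q)\subseteq\mathbf p\,M(\theta,\mathbf v,\pi)\,\mathbf p^{-1}\subseteq M(\mathfrak p).$$
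The basic group $K$ corresponding to the main side omits $b$. It is normalised by the corresponding coordinate of the unit $\pi$, hence by $b$. This gives property 2.

A pump violating property 3 would give a nontrivial unit of $M(\theta,\mathbf v,\pi)$ in $\langle a\rangle\times1$ or $1\times\langle a\rangle$. Together with $\pi$, it would give $K\cap\langle a\rangle\ne1$, contrary to Lemma 6. ∎

### 5.3 A structure statement

For $\mathcal J\subseteq\mathcal L$, call a subgroup $H$ *$(\mathcal J,W)$-tame* if either $b\in H$, or $L[e]\le H$ for some $L\in\mathcal J$ and $|e|\le W$. Any subgroup containing a tame subgroup is tame.

**Proposition 8.** *There is a set $\mathcal J\subseteq\mathcal L$ of infinite groups with the following properties.*

1. *For some $W$, all conjugates of all $\widehat L$ with $L\in\mathcal J$ are $(\mathcal J,W)$-tame.*
2. *For every $k$ there is $W_k$ such that, given $h_1,\dots,h_k\in G$ and $g\ne1$, there is a subgroup $H$ omitting $g$ for which every $h_i^{-1}Hh_i$ is $(\mathcal J,W_k)$-tame.*

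*Proof.* We first combine Lemmas 1 and 7.

> (†) Given $\kappa,k$, there is $\kappa'$ with the following property. For every nonempty trivial word $z'$ and all $h_1,\dots,h_k$, there is $z$ such that each $(z,\kappa)$-piece $\mathfrak p$ with $b\notin K(\mathfrak p)$ satisfies
> $$h_iK(\mathfrak r_i)h_i^{-1}\le L[e']\quad(1\le i\le k),\qquad L[e]\le K(\mathfrak p),$$
> for some $L\in\mathcal L$, integers $e,e'$, and $(z',\kappa')$-pieces $\mathfrak r_i$.

To see this, apply Lemma 7 to $T=\prod_ih_i(z')^Rh_i^{-1}$. The sides of $\mathfrak q$ consist of runs, copies of $(z')^R$, and words for the $h_i^{\pm1}$. Their number has a bound $\beta$ depending only on $\kappa$ and $k$. Put $\kappa'=\kappa(\beta)$ and choose $R$ by Lemma 1.

The copy of $T$ in $\mathfrak q$ starts at $a^{\pm N}$, which is a power of $b$. After translation, apply Lemma 1 to each of its $k$ blocks $(z')^R$. The first alternative is excluded by property 3 of Lemma 7, and the second gives (†).

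Call $\mathcal J$ *forced* if for every $\kappa$ there are $z,W$ such that the group of every $(z,\kappa)$-piece is $(\mathcal J,W)$-tame. There are finitely many such pieces, so it is enough to find some $W$ for each.

The set $\mathcal J_0$ of infinite members of $\mathcal L$ is forced. Indeed, use (†) with $k=1$, taking $z'$ from Lemma 5 with $c$ at least the order of every finite member of $\mathcal L$.

Define
$$\Phi(\mathcal J)=\{L\in\mathcal L:\text{for some }W,\text{ all conjugates of }\widehat L\text{ are }(\mathcal J,W)\text{-tame}\}.$$
We show that if $\mathcal J$ is forced, so is $\Phi(\mathcal J)$. Given $\kappa$, take $\kappa'$ from (†) with $k=|\mathcal L|+1$. Take $z',W$ witnessing that $\mathcal J$ is forced for $\kappa'$.

For each $L\notin\Phi(\mathcal J)$, include among the $h_i$ an element $h$ for which $h^{-1}\widehat Lh$ is not $(\mathcal J,W)$-tame. Any $L$ supplied by (†) has $h_i^{-1}\widehat Lh_i\ge K(\mathfrak r_i)$ for all $i$, and these groups are tame. So $L\in\Phi(\mathcal J)$, as required.

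The map $\Phi$ is monotone. Also $\Phi(\mathcal J_0)\subseteq\mathcal J_0$, because $(\mathcal J_0,W)$-tame groups are infinite and $\widehat L=L$ for finite $L$. Hence the sets $\Phi^n(\mathcal J_0)$ decrease to a forced set $\mathcal J$ with $\Phi(\mathcal J)=\mathcal J$. This proves (1).

For (2), put $T=\prod_ih_iz^Rh_i^{-1}$. The sides of a $(T,\kappa_0)$-piece consist of at most $\beta$ factors of $z^R$ and of the words $h_i^{\pm1}$, where $\beta$ depends only on $k$. Choose $z,W_k$ witnessing that $\mathcal J$ is forced for $\kappa(\beta)$. Then choose $R$ by Lemma 1. By Corollary 2, some $(T,\kappa_0)$-piece has a group $H$ omitting $g$. Lemma 1, applied with no runs, shows that every $h_i^{-1}Hh_i$ is $(\mathcal J,W_k)$-tame. ∎

## 6. Proof of Theorem B

Suppose now that $G$ also acts acylindrically and non-elementarily on a hyperbolic space. Acylindricity means that for each $\epsilon$ there are $R,n$ such that, for any two points at distance at least $R$, at most $n$ elements move both by at most $\epsilon$. We use three standard facts.

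- Every subgroup has bounded orbits, or is virtually cyclic and contains a loxodromic element, or contains infinitely many pairwise independent loxodromic elements [O, Theorem 1.1]. In the last case it is *non-elementary*.
- A loxodromic element $f$ lies in a unique maximal virtually cyclic subgroup $E(f)$. This consists of the elements conjugating some nontrivial power of $f$ to itself or its inverse [DGO, Lemma 6.5 and Corollary 6.6]. In particular, $E(f)$ is self-normalising.
- Suitable powers of two independent loxodromic elements freely generate a free group, by ping-pong.

Apply Section 5 with $a$ loxodromic, and take $\mathcal J,W$ from Proposition 8. The grammar plays no further role.

Give the set of subgroups of $G$ the compact topology inherited from $\{0,1\}^G$. Intersection is continuous. A set of subgroups is *invariant* if it is closed under conjugation.

**Lemma 9.** *In a closed invariant set of infinite subgroups, every member is non-elementary.*

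*Proof.* Suppose that a member $H$ moves a point $o$ by at most $\epsilon$, and take $R,n$ as above. By compactness, some finite set $\Pi$ meets every member in more than $n$ elements. Since $Go$ is unbounded, there are $g,g'$ with $d(go,g'o)\ge R$ and
$$gHg^{-1}\cap\Pi=g'Hg'^{-1}\cap\Pi.$$
This contradicts acylindricity.

So every member contains a loxodromic element. By compactness, some finite set of loxodromic elements meets every member. If a member lay in some $E(f)$, every conjugate of $E(f)$ would equal $E(v)$ for a $v$ in this finite set. Being self-normalising, $E(f)$ would have finite index in $G$, which is impossible. ∎

Let $\mathcal Y$ be the set of subgroups all of whose conjugates are $(\mathcal J,W)$-tame. It is closed and invariant, its members are infinite, and it contains $\widehat L$ for each $L\in\mathcal J$.

**Lemma 10.** *Every finite intersection of members of $\mathcal Y$ is non-elementary.*

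*Proof.* The intersections of $n$ members form a closed invariant set $\mathcal N$. Assume inductively that they are non-elementary. By Lemma 9, it suffices to show that $H\cap N$ is infinite for $H\in\mathcal Y$ and $N\in\mathcal N$.

Suppose instead that $|H\cap N|=c<\infty$. By compactness, choose a finite set $\Pi$ of elements of infinite order that meets every member of $\mathcal N$.

Let $\mathcal X$ be the set of subgroups contained in some limit of conjugates of $H$. It is closed and invariant. Conjugating $N$ simultaneously and passing to limits shows that each member of $\mathcal X$ meets some member of $\mathcal N$ in at most $c$ elements.

*Step 1.* We find a non-elementary $K\in\mathcal X$ and $r\ge1$ with the following property.

> (∗) For every $m$ and every finite $F\subseteq K$, there are $p_0,\dots,p_m\in G$ such that
> $$Q=p_0v_1p_1\cdots v_mp_m$$
> satisfies $QFQ^{-1}\subseteq K$ whenever all $v_i$ lie in $\{1,v\}$ for one $v\in\Pi$, and the number equal to $v$ is divisible by $r$.

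If the normal closure of $b$ lies in $\mathcal X$, take it as $K$, with $r=1$ and all $p_i=1$. It is non-elementary by Lemma 9.

Otherwise compactness gives finitely many conjugates $b_i=h_ibh_i^{-1}$ such that no member of $\mathcal X$ contains them all. Let $\mathcal S$ be the finite set of those groups $h_i\widehat Lh_i^{-1}$, with $L\in\mathcal J$, that lie in $\mathcal X$.

*Claim. Every finite tuple in $\mathcal X\cap\mathcal Y$ has a limit of simultaneous conjugates in which each entry contains a member of $\mathcal S$.*

First let $H'\in\mathcal Y$ omit $b$. Tameness of the groups $b^{-n}H'b^n$ gives an $L\in\mathcal J$ with $L[e]\le H'$ for arbitrarily large $e$. If $L[e]$ increases with $e$, then $\widehat L\le H'$. If it decreases, then $b^{-n}H'b^n$ contains $L[e-n]$, which increases to $\widehat L$. In either case, every limit point of $b^{-n}H'b^n$ as $n\to\infty$ contains $\widehat L$.

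Now, for each $i$ in turn, replace the tuple by a limit point of its conjugates $b_i^{-n}(\cdot)b_i^n$. An entry containing $b_i$ is unchanged. Any other entry comes to contain some $h_i\widehat Lh_i^{-1}$. The latter happens at least once for each entry, and after the last such step the entry is unchanged. This proves the claim. Applied to $H$, it shows that $\mathcal S\neq\emptyset$.

Apply the claim to the tuple of all $v^{-1}Sv$, with $S\in\mathcal S$ and $v\in\Pi\cup\{1\}$. We obtain groups $S\cdot v\in\mathcal S$ such that, for every finite $F\subseteq G$, a single $\phi\in G$ satisfies
$$v\phi\,\bigl(F\cap(S\cdot v)\bigr)\,(v\phi)^{-1}\subseteq S\qquad\text{for all }S,v.$$
Extend the maps $S\mapsto S\cdot v$ to an action on $\mathcal S$ of formal words in the alphabet $\Pi\cup\{1\}$. The letter $1$ may act nontrivially.

Given $n$ and $F$, choose $\phi_n,\dots,\phi_1$ in that order, each time for the finite set of all conjugates produced so far. Then for every word $w=w_1\cdots w_n$, the element $Q_w=w_1\phi_1\cdots w_n\phi_n$ satisfies
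$$Q_w\bigl(F\cap(S\cdot w)\bigr)Q_w^{-1}\subseteq S.\tag{3}$$

The nonempty words induce a finite semigroup of maps of $\mathcal S$. Let $\eta$ be a word inducing an idempotent in its minimal ideal. The words $\eta w\eta$ then induce a finite group with identity $\eta$. Let $r$ be its order, and choose $K\in\mathcal S\cdot\eta$.

For $v_i$ as in (∗), consider the formal word
$$w=\eta\prod_{i=1}^m\bigl(v_i\,\eta\,(1\,\eta)^{r-1}\bigr).$$
In this finite group, a factor with $v_i=1$ gives the identity, and all factors with $v_i=v$ give the same element. So $K\cdot w=K$, and (3) gives (∗). The group $K$ is non-elementary by Lemma 9.

*Step 2.* Replace $N$ by a member of $\mathcal N$ with $|K\cap N|\le c$. Choose a loxodromic $f\in K$, and let $c_0$ bound the orders of finite subgroups of $E(f)$.

Take $m$ large and put $q=|\Pi|^m$. Choose $k_0,\dots,k_q\in K$ in distinct left cosets of $E(f)$. Apply (∗) to
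$$F=\{k_jf^i:0\le i,j\le q\}.$$
Put $P=p_0\cdots p_m$ and $P_i=p_0\cdots p_{i-1}$. For $k\in F$, put $\tilde k=PkP^{-1}$, which lies in $K$.

Let $G$ act on the right cosets of $N$. Every coset is fixed by some element of $\Pi$. Colour each $k\in F$ by a tuple in $\Pi^m$ whose $i$th entry fixes $N\tilde kP_i$.

There are at most $q$ colours. So for each $j$ some colour repeats among the $k_jf^i$, and two values of $j$ have the same repeated colour. We obtain $k,k',k''$ of one colour, with $k^{-1}k'$ a nontrivial power of $f$ and $k^{-1}k''\notin E(f)$. The common centraliser of these two elements lies in $E(f)$ and contains no nontrivial power of $f$. Its order is therefore at most $c_0$.

Some $v\in\Pi$ occurs in $m'\ge m/|\Pi|$ entries of this colour. Call an element $Q$ of the form in (∗) *admissible* if it has $v_i=v$ at a subset of these indices of size divisible by $r$, and $v_i=1$ elsewhere.

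For admissible $Q$, the definition of the colour gives $N\tilde kQ=N\tilde kP=NPk$, and likewise for $k'$ and $k''$. Hence
$$\tilde k\,Q(k^{-1}k')Q^{-1}\,\tilde k'^{-1}\in N.$$
By (∗), this element also lies in $K$. So $Q(k^{-1}k')Q^{-1}$ takes at most $c$ values, and the same holds with $k''$ in place of $k'$. There are therefore at most $c^2c_0$ admissible elements $Q$.

On the other hand, put $\delta_i=P_ivP_i^{-1}$. The elements $QP^{-1}$ are the ordered products of the $\delta_i$ over subsets of the $m'$ indices of size divisible by $r$. If many of the $\delta_i$ are distinct, varying the last factor in a product of $r$ factors gives many values. Otherwise one element $\delta$ repeats many times, and the powers $\delta^{rj}$ are distinct because $v$ has infinite order. So the number of admissible elements tends to infinity with $m$, a contradiction. ∎

We now contradict part (2) of Proposition 8. By Lemma 10, the group $\bigcap_{L\in\mathcal J}\widehat L$ contains a loxodromic element independent of $b$. (An empty intersection means $G$.) Passing to a power, we obtain $\gamma$ in this intersection and $n_0\ge1$ such that $\gamma$ and $b^{n_0}$ freely generate a free group.

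Put $k=3\cdot9^5$. For each $L\in\mathcal J$ and $|e|\le W_k$, there is a sign $\varepsilon$ such that
$$b^{\varepsilon j}\gamma b^{-\varepsilon j}\in L[e]\tag{4}$$
for all large $j$. Choose a positive multiple $n$ of $n_0$ such that, in every case, (4) holds for all $j\ge n$. Define
$$t=b^{2n},\qquad\gamma_i=t^i\gamma t^{-i}\quad(0\le i\le3),$$
$$\sigma=\gamma_0^{-1}\gamma_1\gamma_2^{-1}\gamma_0,\qquad g=\sigma\gamma_3\sigma^{-1}\gamma_3^{-1}.$$
The $\gamma_i$ freely generate a free group, so $g\ne1$.

Apply part (2) of Proposition 8 to $g$ and the elements $hb^n,hb^{3n},hb^{5n}$, where $h$ runs over the products of at most five of the $\gamma_i^{\pm1}$. We obtain a subgroup $H$ omitting $g$. For each such $h$, the coset $\omega=Hh$ has the following property:
$$\text{either $t$ fixes $\omega$, or at most one of $\gamma_0,\dots,\gamma_3$ moves $\omega$.}\tag{5}$$

Indeed, suppose that $t$ moves $\omega$, and let $i\in\{0,1,2\}$. The stabiliser of $\omega b^{(2i+1)n}$ is tame and omits $b$, so it contains some $L[e]$ with $L\in\mathcal J$ and $|e|\le W_k$. By (4), $\omega$ is fixed either by all $\gamma_j$ with $j\le i$ or by all $\gamma_j$ with $j>i$. This proves (5).

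Next, let $\omega=Hh$ with $h$ a product of at most four of the $\gamma_i^{\pm1}$. We show that $\sigma$ and $\gamma_3$ do not both move $\omega$. Suppose that $\sigma$ moves it, and put $\omega'=\omega\gamma_0^{-1}$. Then $\omega'\gamma_1\ne\omega'\gamma_2$.

- Suppose that $t$ moves $\omega'$. One of $\gamma_1,\gamma_2$ moves $\omega'$, so by (5) both $\gamma_0$ and $\gamma_3$ fix it. Thus $\omega=\omega'$ is fixed by $\gamma_3$.
- Suppose that $t$ fixes $\omega'$. Then $\omega'\gamma_i=\omega t^{-i}$, so $t$ moves $\omega$. In particular $\omega\neq\omega'$, so $\gamma_0$ moves $\omega$. By (5), $\gamma_3$ fixes $\omega$.

Finally, if $\sigma$ moves the coset $H$, it also moves $H\sigma$, so $\gamma_3$ fixes both. If $\gamma_3$ moves $H$, then $\sigma$ fixes both $H$ and $H\gamma_3$. In these cases, and also when both elements fix $H$, we get $H\sigma\gamma_3=H\gamma_3\sigma$. Hence $g\in H$. This contradiction proves Theorem B. ∎
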